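\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Vb}{\overline{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
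\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\GL}{\mathrm{GL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{conjMT}{Conjecture MT}
\newtheorem*{conjAl}{Conjecture Al}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Galois-stable algebras on Tate modules]{Galois-stable algebras on Tate modules and the simple factors of the Mumford--Tate group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field and $\ell$ a prime. We prove that every Galois-stable semisimple subalgebra of $\End(V_\ell A)$ is stable under the Mumford--Tate group. The commutative case is due to Faltings, and the same assertion for all subalgebras is equivalent to the Mumford--Tate conjecture. The main step shows that the $\ell$-adic monodromy Lie algebra has simple image in each simple factor of the Mumford--Tate Lie algebra. It rests on a height inequality for \'etale covers and a zero estimate for Hecke orbits. We give applications to $\ell$-independence.
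\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conjectures}
Let $A$ be an abelian variety over a number field $K\subset\C$, and put $V:=H_1(A(\C),\Q)$. Denote by $\bG\subset\GL_V$ the Mumford--Tate group, and by $\bG_\ell$ the Zariski closure of the image of $\Gal(\overline K/K)$ acting on the Tate module $V_\ell=V\otimes\Q_\ell$. For a fixed prime $\ell$, write
$$\Vb:=V\otimes\Qlb,\qquad \fg:=\Lie\bG\otimes\Qlb,\qquad \fh:=\Lie\bG_\ell\otimes\Qlb .$$
One has $\fh\subset\fg$ by \cite{De82}. Mumford and Tate predicted equality.

\begin{conjMT}
The Lie algebras $\fh$ and $\fg$ are equal.
\end{conjMT}

This conjecture is the expected source of all $\ell$-independence statements for $A$. Hui \cite{Hu16} studied two of them: the compatibility of the maximal abelian subrepresentations of the cohomology (his Conjecture Ab), and the $\ell$-independence of the Tate conjecture. He proved both under restrictions on the simple factors of $\bG_\ell$. See \cite{BH24,HL25} for later results of this kind.

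\begin{definition}
A subalgebra $R\subset\End(\Vb)$, always associative and containing $1$, is \emph{stable} under a Lie algebra $\fa\subset\End(\Vb)$ if $[\fa,R]\subset R$.
\end{definition}

Thus $R$ is stable under $\fh$ exactly when an open subgroup of $\Gal(\overline K/K)$ normalizes it.

\begin{conjAl}
Every subalgebra of $\End(\Vb)$ stable under $\fh$ is stable under $\fg$.
\end{conjAl}

Conjecture MT for $A$ is equivalent to Conjecture Al for $A^2$. Indeed, apply the latter to the algebra of matrices $\left(\begin{smallmatrix}c&\xi\\0&c\end{smallmatrix}\right)$ with $c\in\Qlb$ and $\xi\in\fh$. It shows that $\fh$ is an ideal of $\fg$, and then $\fh=\fg$ by Theorem \ref{known}(i),(ii) below.

Faltings' theorem \cite{Fa83} gives Conjecture Al for commutative semisimple subalgebras: $\fg$ preserves every direct sum decomposition that $\fh$ preserves. It gives no such control over tensor product decompositions. The first difficulty arises for fourfolds with $\End(A_{\overline K})=\Z$, where $\fh^{\der}$ might be $\mathfrak{sl}_2^3$ while $\fg^{\der}$ is $\mathfrak{sp}_8$ \cite{Mu69,No00}. The general results towards Conjecture MT in \cite{Pi98,Va08} have hypotheses that exclude this situation.

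\subsection{Theorems}
The following two theorems hold for every $A$, $K$ and $\ell$.

\begin{thm}\label{thm1}
Every semisimple subalgebra of $\End(\Vb)$ stable under $\fh$ is stable under $\fg$.
\end{thm}

In particular, $\fg$ preserves every decomposition of a submodule of $\Vb$ as a tensor product of $\fh$-modules. For a simple ideal $\fs$ of $\fg$, let $\pr_\fs:\fg\to\fs$ be the projection. Theorem \ref{thm1} will be deduced from the next statement.

\begin{thm}\label{thm2}
For every simple ideal $\fs$ of $\fg$, the Lie algebra $\pr_\fs(\fh)$ is simple.
\end{thm}

We do not prove Conjecture MT itself. Our method compares two different simple ideals of $\fh$, and it does not exclude that a single one sits properly inside $\fs$ through an exterior power or a spin representation.\footnote{A very general rationality statement for $2$-adic monodromy groups is quoted in \S8 of the recent preprint arXiv:2612.33855. We have not been able to check its source, and we make no use of it.}

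\subsection{Applications}

\begin{cor}\label{cor1}
Suppose that each simple ideal $\fa$ of $\fh$ has a module $W_\fa$ such that $\fa$ is $\mathfrak{sl}(W_\fa)$, $\mathfrak{sp}(W_\fa)$ or $\mathfrak{so}(W_\fa)$, and every nontrivial irreducible $\fa$-submodule of $\Vb$ is $W_\fa$ or its dual. Then $\fh=\fg$.
\end{cor}

\begin{example}
If $\fh^{\der}=\mathfrak{sl}_2^3$ acts by the tensor product of the three standard representations, then $\fg^{\der}=\mathfrak{sl}_2^3$.
\end{example}

The theorems also remove the restrictions on Lie types from the results of \cite{Hu16} on abelian varieties. Embed each $\Q_\ell$ in $\C$.

\begin{cor}\label{cor2}
The conjugacy class of $\bG_\ell^\circ(\C)$ in $\GL(V\otimes\C)$ does not depend on $\ell$. Neither does the validity of the Tate conjecture for $A_{\overline K}$ in any given codimension. If the groups $\bG_\ell$ are connected, then for each $i$ the abelian parts of the $H^i(A_{\overline K},\Q_\ell)$ form a rational strictly compatible system.
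\end{cor}

\subsection{Idea and structure of the paper}
Suppose two simple ideals of $\fh$ project nontrivially to $\fs$. After tensoring $A$ with a totally real field, the first ideal produces a Galois-stable family of isogenous abelian varieties. This family is Zariski dense in a locally symmetric variety $Y$ attached to $\fs$. The second ideal, through a Frobenius torus, produces an endomorphism $u$ of the reduction at a place $v$. As the two ideals commute, $u$ persists on the reduction of every member of the family.

Now add a level structure of order $\ell^j$. Since $u$ does not commute with $\fs$, the family occupies $v$-adically only a proportion $O(\ell^{-j})$ of the sheets of the resulting cover of $Y$. An auxiliary function then forces its members to have height at least a power of $\ell^j$, outside a hypersurface of degree $\ell^{O(j)}$. But a zero estimate finds a member of height $O(j)$ outside any such hypersurface.

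Several ingredients have precedents. Xie and Yang \cite{XY26} recently reproved Faltings' theorem by passing to one reduction and using non-archimedean equidistribution. The height inequality belongs to the circle of ideas of Runge's method; compare also the use of \'etale covers in \cite{ELV23}. The zero estimate combines the descending chains familiar from transcendence theory with the Hecke criterion of Edixhoven and Yafaev \cite{EY03}. Lemma \ref{factors} uses a construction of Deligne \cite{De79} in the manner of \cite{Va08,Co19}.

Section 2 contains the height inequality and the proofs of the results above. The appendix proves the zero estimate.

\section{The simple factors of the monodromy group}

\subsection{Known results}
We enlarge $K$ freely, and assume that $\bG_\ell$ is connected for all $\ell$ \cite{Se81}.

\begin{thm}\label{known}
\begin{enumerate}[(i)]
\item \cite{Fa83} The $\fh$-module $\Vb$ is semisimple. The commutants of $\fh$ and of $\fg$ in $\End(\Vb)$ are both equal to $\End(A_{\overline K})\otimes\Qlb$.
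\item \cite[Thm.~1.3.1]{Va08}, \cite{UY13} The centers of $\fh$ and $\fg$ are equal.
\item \cite[Cor.~5.11]{Pi98} Each simple ideal of $\fh$ is of classical type, and its nontrivial irreducible submodules in $\Vb$ are minuscule.
\item \cite{Se81}, \cite[\S2.1]{Hu16} For $v$ in a set of places of density one, a Frobenius element at $v$ generates a Zariski dense subgroup of a maximal torus of $\bG_\ell$.
\item \cite{KZ21} If $v\nmid2$ is a place of good reduction, the Frobenius class in the variety of semisimple conjugacy classes of $\bG$ is a $\Q$-point, the same for all $\ell$ prime to $v$.
\end{enumerate}
\end{thm}

Part (v) is needed only for Corollary \ref{cor2}. By (i), $\fh$ and $\fg$ have the same submodules in $\Vb$.

\subsection{Heights on \'etale covers}\label{sec:height}
This subsection does not involve abelian varieties. Let $v$ be a finite place of $K$, with local ring $\cO\subset K$, uniformizer $\varpi$, and residue field $\kappa$ of characteristic $p$. Fix an extension of $v$ to $\overline K$. A $\overline K$-point of an $\cO$-scheme \emph{specializes to} a subset of the special fiber if it extends over the valuation ring of $\overline K$ and its reduction lies in that subset.

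Fix a normal integral projective flat $\cO$-scheme $\cX$ of relative dimension $n\geq1$, a dense open subscheme $\cV\subset\cX$, and a dominant morphism $t=(t_0:\dots:t_n):\cX\to\PP^n_\cO$. Put $L:=t^*\cO(1)$, and let $h$ be the absolute logarithmic height on $\PP^n$. The letter $C$ denotes large constants that depend only on the fixed data and may change from line to line.

\begin{definition}
A connected finite \'etale cover $\cV'\to\cV$ has \emph{size at most $D$} if its function field is generated over $K(t_1/t_0,\dots,t_n/t_0)$ by a root of a nonzero polynomial in $\Z[t_1/t_0,\dots,t_n/t_0][w]$ of total degree at most $D$, whose coefficients have absolute value at most $e^D$.
\end{definition}

\begin{thm}\label{height}
Let $\cV'\to\cV$ be a connected Galois \'etale cover of degree prime to $p$ and size at most $D$, where $D\geq2$ is an integer. Let $\cW$ be an open and closed subset of $\cV'_\kappa$ that contains at most a proportion $\varepsilon>0$ of each geometric fiber over $\cV_\kappa$. Then there is a nonzero form $\Phi$ on $\PP^n_K$ of degree at most $D^C$ with the following property. If all conjugates over $K$ of a point $y\in\cV'(\overline K)$ specialize to $\cW$, then
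$$\Phi(t(y))=0\qquad\text{or}\qquad h(t(y))\geq C^{-1}\varepsilon^{-1/(n+1)}-C .$$
\end{thm}

Let $\cX'$ be the normalization of $\cX$ in the function field of $\cV'$. We first count the conditions imposed by vanishing along a component of the special fiber. It is essential that $C$ does not depend on the cover.

\begin{lemma}\label{count}
Let $E'$ be an irreducible component of $\cV'_\kappa$, of degree $d(E')$ over a component $E$ of $\cV_\kappa$. For $N\geq1$ and $i\geq0$, put $I_i:=\{f\in H^0(\cX',L^N):\ord_{E'}f\geq i\}$. Then
$$\log|I_i/I_{i+1}|\leq C\,d(E')\,(N+i)^n .$$
\end{lemma}

\begin{proof}
Let $\widetilde E$ and $\widetilde E'$ be the normalizations of the closures of $E$ and $E'$. They are projective of dimension $n$ over $\kappa$. Fix a rational function $z$ on $\cX$ with $\ord_Ez=1$. The map $f\mapsto(f/z^i)|_{E'}$ embeds $I_i/I_{i+1}$ in the rational sections of $L^N$ on $\widetilde E'$. We bound their poles.

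Let $\xi$ be a prime divisor of $\widetilde E$. Its generic point maps to a point of codimension two of $\cX$, at which we localize. By resolution of two-dimensional schemes \cite{Li78}, there is a regular modification, independent of the cover, on which $\operatorname{div}z$, the exceptional locus and the complement of $\cV$ lie in a strict normal crossings divisor. Now $\xi$ gives a closed point on the strict transform of $E$. Choose local parameters $z_1,z_2$ there such that $E=\{z_1=0\}$, the cover is \'etale outside $\{z_2=0\}$, and $z=z_1z_2^{b(\xi)}$ up to a unit.

Since the cover is Galois of degree prime to $p$, Abhyankar's lemma \cite[XIII, \S5]{SGA1} shows that each strict henselization of the normalized cover above this point is obtained by adjoining a root of $z_2$. In such a ring $z_1$ is still prime. Hence, at the points lying on $E'$, every $f\in I_i$ is divisible by $z_1^i$. The poles of $(f/z^i)|_{E'}$ above $\xi$ are therefore bounded by the pullback of $i\,|b(\xi)|\,\xi$. For all but finitely many $\xi$, no modification is needed and $b(\xi)=0$.

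Choose a very ample line bundle $H$ on $\widetilde E$ such that $H\otimes L^{-1}$ has a nonzero section and $H$ has a nonzero section vanishing on $\sum|b(\xi)|\xi$. Multiplying by powers of these sections embeds $I_i/I_{i+1}$ in $H^0(\widetilde E',H^{N+i})$. An ample, globally generated line bundle of degree $\delta$ on an irreducible $n$-dimensional projective variety over $\overline\kappa$ has at most $\delta+n$ independent sections. Applying this to the geometric components of $\widetilde E'$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Let $d$ be the degree of $\cX'$ over $\PP^n$, so that $\deg(\cV'/\cV)\leq d\leq D$. Let $\varphi$ be the given generator of the function field, and write its equation as $b_0\varphi^e+\dots+b_e=0$, where the $b_i$ are integral forms of degree $D$ in $t_0,\dots,t_n$ and $b_0\neq0$. Then $\theta:=b_0\varphi$ satisfies
$$\theta^e+b_1\theta^{e-1}+b_0b_2\theta^{e-2}+\dots+b_0^{e-1}b_e=0 .$$
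So $\theta\in H^0(\cX',L^D)$. Give $L$ the norms defined by $\max_i|t_i|$. Then $\|\theta\|\leq1$ at the finite places and $\|\theta\|\leq e^{CD}$ at the infinite ones.

Put $N:=2D^2$ and consider the sections
$$f=\sum_{k<d}P_k(t)\,\theta^k\in H^0(\cX',L^N),$$
where $P_k$ is a form of degree $N-kD\geq N/2$ with integer coefficients in $[0,e^N]$. They are distinct, and there are at least $\exp(dN^{n+1}/C)$ of them.

Let $T\geq N$ be an integer. Call two sections equivalent if their difference has order at least $T\ord_{E'}\varpi$ along every irreducible component $E'$ of $\cW$. The degrees $d(E')$ of these components above a given $E$ add up to at most $\varepsilon d$. By Lemma \ref{count}, there are at most $\exp(C\varepsilon dT^{n+1})$ equivalence classes. Take
$$T:=\lfloor c\,\varepsilon^{-1/(n+1)}N\rfloor$$
with a sufficiently small constant $c>0$. We may assume $T\geq N$, since otherwise the height bound is trivial. Two of our sections are then equivalent. Let $f\neq0$ be their difference.

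By normality, $f$ is divisible by $\varpi^T$ on a neighborhood of $\cW$. For $y$ as in the theorem, this gives $\|f(y)\|\leq|\varpi|^T$ at every place of $K(y)$ above $v$. Moreover $\|f(y)\|\leq1$ at the other finite places, and $\|f(y)\|\leq e^{CN}$ at the infinite ones. If $f(y)\neq0$, the product formula yields
$$N\,h(t(y))\geq T/C-CN,$$
which is the required inequality. Finally, let $\Phi$ be the norm of $f$ down to $\PP^n_K$. It is a nonzero form of degree $dN$, and its pullback is divisible by $f$. Thus $f(y)=0$ implies $\Phi(t(y))=0$.
\end{proof}

\subsection{A Galois-stable Hecke orbit}\label{sec:orbit}
Let $\fs$ be a simple ideal of $\fg$. By Theorem \ref{known}(i),(ii), $\pr_\fs(\fh)$ is nonzero and semisimple. In this subsection we assume that it is not simple. Then $\fh$ has two different simple ideals $\fa,\fa'$ with nonzero projections to $\fs$. Put $\fn:=\pr_\fs(\fa)$. The Galois group normalizes $\fn$. Fix an embedding $\overline\Q\subset\Qlb$ and a polarization of $A$.

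\subsubsection*{An endomorphism of a reduction}
Choose a place $v\nmid\ell$ of good reduction as in Theorem \ref{known}(iv), with residue field of order $q$ and characteristic $p$, and extend it to $\overline K$. Let $\pi$ be the Frobenius endomorphism of the reduction. For each eigenvalue $\alpha$ of $\pi$, let $e_\alpha\in\overline\Q[\pi]$ be the projector onto its eigenspace.

A coroot of $\fa'$, with respect to the maximal torus generated by $\pi$, has the form $\sum n_\alpha e_\alpha$ with $n_\alpha\in\Z$. It lies in the symplectic Lie algebra, so $n_{q/\alpha}=-n_\alpha$. Every complex conjugation sends $\alpha$ to $q/\alpha$, and hence changes the sign of this element. Multiply it by a nonzero totally imaginary element of the CM field generated by the $\alpha$. We obtain a polynomial $u$ in $\pi$, with totally real coefficients, that acts on $\Vb$ as a nonzero element of $\fa'$. Therefore
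\begin{equation}\label{commute}
[u,\fn]=0,\qquad [u,\fs]\neq0 .
\end{equation}

\subsubsection*{A totally real field}
The field of definition $F_0\subset\overline\Q$ of $\fs$ is totally real, since $\bG^{\mathrm{ad}}_\R$ is an inner form of a compact group. Let $\fs_0$ be the corresponding $F_0$-form of $\fs$. By Krasner's lemma, we can choose a totally real field $F_1\subset\overline\Q$ that contains $F_0$ and the coefficients of $u$, and whose completion in $\Qlb$ is as large as we like. We require that $\fn$ be defined and split over this completion, and that its degree over $\Q_\ell$ exceed $\dim\bG_\ell$.

Take an odd prime $r\neq\ell$ that splits completely in $F_1$. Choose a totally positive $\delta\in F_1$ that is a square in the above completion, has valuation one at a single prime over $r$, and is a unit at the other primes over $r$. Put $F:=F_1(\sqrt\delta)$, and let $\lambda$ be the place of $F$ induced by $\Qlb$. Then:
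\begin{enumerate}[(a)]
\item $[F_\lambda:\Q_\ell]>\dim\bG_\ell$, and $\fn$ is split over $F_\lambda$;
\item there is a place $\lambda^*\neq\lambda$ of $F$ with the same restriction to $F_1$;
\item every proper subfield of $F$ is contained in $F_1$.
\end{enumerate}
To check (c), note that an inertia group at $r$ acts on the embeddings of $F$ through a transposition of two embeddings that agree exactly on $F_1$. A proper subfield partitions the embeddings into blocks of size at least two. A transposition preserves such a partition only if its two points lie in one block.

\subsubsection*{The orbit}
After enlarging $K$, there is a principally polarized abelian variety $B/K$, isogenous to $A^{[F:\Q]}$, with $H_1(B(\C),\Q)=V\otimes F$ and with polarization given by that of $A$ and the trace form of $F$. Multiplying $u$ by an integer, we regard it as an endomorphism of the reduction of $B$. It acts on
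$$V_\ell B=\bigoplus_{\lambda'\mid\ell}V\otimes F_{\lambda'},$$
and its $\lambda$-component satisfies \eqref{commute}.

Let $\bS$ be the simply connected $F$-group with Lie algebra $\fs_0\otimes_{F_0}F$, and put $\bM:=\mathrm{Res}_{F/\Q}\bS$. The group $\bM$ acts symplectically on $V\otimes F$ and is normalized by $\bG$. Let $N\subset\bS(F_\lambda)$ be the subgroup generated by the exponentials of the nilpotent $F_\lambda$-rational elements of $\fn$. It is unbounded and acts only on the $\lambda$-component. Thus
\begin{equation}\label{normal}
\text{the image of $N$ in $\GL(V_\ell B)$ commutes with $u$ and is normalized by $\Gal(\overline K/K)$.}
\end{equation}

Let $x$ be the point of the Siegel space defined by $B$, and put $X:=\bM(\R)x$. This is a holomorphically embedded Hermitian symmetric domain. Its dimension $n$ is positive, because the Hodge structure is nontrivial on each $\Q$-simple factor of $\bG^{\mathrm{ad}}$.

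Fix $m\geq3$ prime to $p\ell$ and a basis of $H_1(B(\C),\Z)$, and enlarge $K$ so that $B[m\ell]$ is rational. Let $U\subset\bS(F_\lambda)$ be the subgroup that preserves $T_\ell B$ and acts trivially modulo $\ell$. Choose a neat compact open subgroup $U^\lambda$ of the finite adelic points of $\bS$ away from $\lambda$ that preserves the adelic Tate module and acts trivially modulo $m\ell$. Put $\Lambda:=\bS(F)\cap U^\lambda$. For compact open $U'\subset\bS(F_\lambda)$, put
$$Y_{U'}:=\Lambda\backslash\bigl(X\times\bS(F_\lambda)/U'\bigr)=(\Lambda\cap U')\backslash X .$$
The equality holds by strong approximation \cite[Thm.~7.12]{PR94}.

Let $\cA_j$, for $j\geq1$, be the moduli scheme over $\Z[1/m\ell]$ of principally polarized abelian schemes of dimension $\dim B$ with a basis of the $m\ell^j$-torsion. There is a finite morphism $Y_U\to\cA_{1,\C}$. It sends $[x,g]$ to the abelian variety $B_g$, related to $B$ by an $\ell$-power isogeny, whose Tate lattice is $g\,T_\ell B$ with the basis transported by $g$. Let $\cL$ be a power of the Hodge bundle, viewed as an ample line bundle on the Baily--Borel compactification of $Y_U$. Write $\|g\|$ for the operator norm with respect to $T_\ell B$.

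\begin{prop}\label{zero}
There is a constant $C$ with the following property. For every $\Delta\geq1$ and every nonzero section $s$ of $\cL^\Delta$, there is $g\in N$ with $\log\|g\|\leq C\log(2\Delta)$ and $s([x,g])\neq0$.
\end{prop}

The proof is in the appendix.

\subsection{Proofs of the theorems in \S1}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose the theorem fails, and keep the notation of \S\ref{sec:orbit}. Constants are independent of $j$ and $g$.

\emph{Step 1: the covers.}
By Proposition \ref{zero}, the algebraic points $B_g$, $g\in N$, are Zariski dense in the image of $Y_U$. After enlarging $K$, this image is therefore defined over $K$. Let $Y$ be its normalization. Choose a finite morphism $t$ from its closure in the minimal compactification $\cA^*_{1,K}$ to $\PP^n_K$, given by sections of a power $\cL$ of the Hodge bundle.

The fixed basis gives a map from $X$ to $(Y\times_{\cA_1}\cA_j)(\C)$. Let $Y_j$ be the connected component over $K$ that contains its image. The cover $Y_j\to Y$ is Galois, and its group $\Gamma_j\subset\GL(T_\ell B/\ell^j)$ is an $\ell$-group. Strong approximation has two consequences. First, $\Gamma_j$ contains the image of $U$, because it contains that of $\Lambda\cap U$. Second, for each $g\in N$, the variety $B_g$ with its transported basis comes from a point of $X$, and so lifts to a point $y_{g,j}\in Y_j(\overline K)$.

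The cover $Y_j$ has size at most $\ell^{Cj}$. Indeed, its function field is generated by fixed generators of $K(Y)$ and the coordinates of $2\dim B$ points of order $\ell^j$ on the generic abelian variety. Fix a projectively normal embedding of this variety by a symmetric line bundle. Iterating the formulas for multiplication by $\ell$ expresses multiplication by $\ell^j$ by integral polynomials, in the coordinates and the fixed generators, of degree and logarithmic height $O(\ell^{2j})$. By elimination in a fixed number of variables (the arithmetic B\'ezout theorem \cite{BGS94}), an integral linear combination of all these generators, with coefficients $\ell^{O(j)}$, satisfies an equation of degree and logarithmic height $\ell^{O(j)}$. Some such combination is a primitive element.

\emph{Step 2: the model.}
Work over the local ring $\cO$ of $v$. Let $\cE\to\cA_{1,\kappa}$ be the scheme of endomorphisms $u'$ of the universal abelian scheme with $\Tr(u'u'^\dagger)=\Tr(uu^\dagger)$, where $\dagger$ is the Rosati involution. This scheme is finite and unramified over $\cA_{1,\kappa}$. By generic flatness, $\cA_{1,\kappa}$ is a finite disjoint union of reduced locally closed subschemes $Z_i$ over which $\cE$ is finite \'etale.

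Let $J_i$ be the ideal sheaf of the reduced closure $\overline Z_i$ in $\cA^*_{1,\cO}$. It contains $\varpi$. Form the fiber product of the blow-ups of all the $J_i$, and multiply it by $\PP^n_\cO$. Let $\cX$ be the normalization of the closure of the graph of $t$ in this scheme. Let $\cV_i\subset\cX$ be the open set that lies over $\cA_{1,\cO}\setminus(\overline Z_i\setminus Z_i)$ and on which $\varpi$ generates $J_i\cO_\cX$. The special fiber of $\cV_i$ maps into $Z_i$. Put $\cV:=\bigcup\cV_i$. Its generic fiber is $Y$, and $Y_j$ extends to a Galois \'etale cover $\cV'_j\to\cV$, a component of $\cV\times_{\cA_1}\cA_j$. The data $(\cX,\cV,t)$ do not depend on $j$.

Every conjugate of $y_{g,j}$ specializes to the special fiber of $\cV'_j$. To see this, note that its image in $\cA_1$ has good reduction and is defined over $K(B[\ell^\infty])$, which is unramified at $v$. If the reduction lies in $Z_i$, the ideal $J_i$ therefore pulls back to $(\varpi)$ along this point. Hence the corresponding point of $Y$ specializes into $\cV_i$.

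\emph{Step 3: the occupied sheets.}
Let $\Omega_j$ be the set of reductions modulo $\ell^j$ of the matrices $\sigma^{-1}u\sigma$ on $T_\ell B$, for $\sigma\in\Gal(\overline K/K)$. Let $\cW_j\subset\cV'_{j,\kappa}$ be the set of points at which some endomorphism in the geometric fiber of $\cE$ has its matrix on the $\ell^j$-torsion in $\Omega_j$. This matrix is locally constant on $\cE\times_{\cA_1}\cA_j$, and $\cE$ is finite \'etale over each $Z_i$. Hence $\cW_j$ is open and closed.

The conjugate $\sigma y_{g,j}$ has Tate lattice $\sigma g\,T_\ell B$, with the basis transported by $\sigma g$. By \eqref{normal}, the matrix of $u$ in this basis is
$$(\sigma g)^{-1}u(\sigma g)=\sigma^{-1}(\sigma g\sigma^{-1})^{-1}u(\sigma g\sigma^{-1})\sigma=\sigma^{-1}u\sigma .$$
This matrix is integral. So $u$ is an endomorphism of the reduction of $\sigma B_g$, with the same value of $\Tr(uu^\dagger)$. Thus all conjugates of $y_{g,j}$ specialize to $\cW_j$.

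We have $|\Omega_j|\leq C\ell^{j\dim\bG_\ell}$. On the other hand, by \eqref{commute}, the orbit of $u$ under conjugation by $U$ is an $\ell$-adic manifold of dimension at least $[F_\lambda:\Q_\ell]$. The Galois group normalizes the image of $U$. By (a), each $\omega\in\Omega_j$ therefore has at least $\ell^{j(\dim\bG_\ell+1)}/C$ conjugates under $\Gamma_j$.

A geometric fiber of $\cV'_j\to\cV$ is a $\Gamma_j$-torsor. The points of it at which a given endomorphism has matrix $\omega$ form at most one coset of the stabilizer of $\omega$. The fibers of $\cE$ have bounded cardinality. Hence the proportion of any fiber that lies in $\cW_j$ is at most
$$C\sum_{\omega\in\Omega_j}|\Gamma_j\cdot\omega|^{-1}\leq C\ell^{-j}.$$

\emph{Step 4: the contradiction.}
Apply Theorem \ref{height} to $\cV'_j$ and $\cW_j$. It gives a form $\Phi_j$ of degree at most $\ell^{Cj}$. By Proposition \ref{zero}, there is $g\in N$ with $\log\|g\|\leq Cj$ and $\Phi_j(t(y_{g,j}))\neq0$. Consequently
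$$h(t(y_{g,j}))\geq C^{-1}\ell^{j/(n+1)}-C .$$
But $B_g$ is related to $B$ by an isogeny of degree at most $\ell^{Cj}$. An isogeny changes the stable Faltings height by at most half the logarithm of its degree, and the Weil height for the Hodge bundle is bounded above by a linear function of the Faltings height \cite{Fa83}. So $h(t(y_{g,j}))\leq Cj$. This is absurd for large $j$.
\end{proof}

To deduce Theorem \ref{thm1}, we need Faltings' theorem for tensor factors. If $\fg^{\der}=\fb\oplus\fb'$ is a sum of ideals, each irreducible submodule of $\Vb$ is an exterior tensor product $W\boxtimes W''$. We call $W$, viewed as a $\fg^{\der}$-module through $\fb$, a \emph{tensor factor} of $\Vb$. The dual of a tensor factor is again one.

\begin{lemma}\label{factors}
An isomorphism of $\fh^{\der}$-modules between two tensor factors $W,W'$ of $\Vb$ is an isomorphism of $\fg^{\der}$-modules.
\end{lemma}

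\begin{proof}
We follow the construction of \cite[2.3.10]{De79}. Complex conjugation acts on the Dynkin diagram of $\bG^{\der}$ by the opposition involution, and Brauer classes are split by cyclotomic extensions. Hence $W$ and $W'$ have forms $W_E,W'_E$ over a CM field $E\subset\Qlb$.

Let $\mu$ be the component of the Hodge cocharacter in $\Lie\bG^{\der}\otimes\C$. For each $\tau:E\to\C$, the element $\mu$ has on $W_E\otimes_\tau\C$ either two eigenvalues that differ by one, or a single eigenvalue. In the first case, assign the types $(-1,0)$ and $(0,-1)$ to the eigenspaces, in the same order as on $V$. In the second case, assign either type to the whole space, and make the opposite choice at $\overline\tau$. Since $\overline\mu=-\mu$, this defines a Hodge structure on $W_E$. It is polarizable, because its Weil operator induces a Cartan involution on the derived group and the norm one torus of $E$ is compact. Thus it comes from an abelian variety $A_W$ with multiplication by $E$. Define $A_{W'}$ likewise.

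The derived Mumford--Tate Lie algebra of $A\times A_W\times A_{W'}$ maps isomorphically to that of $A$. In a spreading out over a $\overline\Q$-variety, the connected geometric monodromy group is semisimple and trivial on $A$, hence trivial. So these varieties are defined over a number field, which we may take to be $K$ and to contain all conjugates of $E$. The derived $\ell$-adic Lie algebra of the product is again $\fh^{\der}$. After enlarging $K$, the given isomorphism thus identifies the Galois representation $W'$ with a twist $W\otimes\chi$ by a character.

At the various embeddings $K\to\Qlb$, the Hodge--Tate multiplicities of $W$ are the Hodge numbers of the various $W_E\otimes_\tau\C$. The weights of $W'$ are shifts of those of $W$. So at each $\tau$, either the Hodge numbers of $W_E$ and $W'_E$ agree, or both spaces have a single type. By changing the choices made for $W'_E$, we arrange that they agree at every $\tau$.

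Now $\det_EW_E$ and $\det_EW'_E$ are isomorphic Hodge structures. By \cite{De82} their Galois characters agree on an open subgroup, so $\chi$ has finite order. By Theorem \ref{known}(i) for $A_W\times A_{W'}$, the given isomorphism commutes with the Mumford--Tate group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $R$ be semisimple and stable under $\fh$. Its central idempotents commute with $\fh$, hence with $\fg$. We may therefore work on one summand $P\otimes Q$ of $\Vb$ on which $R$ acts as $\End(P)$. Derivations of $\End(P)$ are inner, so this summand is a tensor product of semisimple $\fh$-modules. Decompose them into irreducibles, $P=\bigoplus P_a$ and $Q=\bigoplus Q_b$.

No simple ideal of $\fh$ acts nontrivially on both $P$ and $Q$, by Theorem \ref{known}(iii): a sum of two nonzero dominant weights is not minuscule. Write $\fh^{\der}=\fa_P\oplus\fa_Q$, where $\fa_P$ acts trivially on $Q$ and $\fa_Q$ acts trivially on $P$. By Theorem \ref{thm2}, there is a decomposition into ideals $\fg^{\der}=\fb_P\oplus\fb_Q$ with $\fa_P\subset\fb_P$ and $\fa_Q\subset\fb_Q$.

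Each $P_a\otimes Q_b$ is an irreducible $\fh$-submodule of $\Vb$, hence a $\fg$-submodule. Since $\fb_P$ commutes with $\fa_Q$, it acts there through a representation on $P_a$ that extends the action of $\fa_P$. By Lemma \ref{factors}, applied to the identity of $P_a$, this representation does not depend on $b$. Hence $\fb_P$ acts on $P\otimes Q$ through $\End(P)$. In the same way $\fb_Q$ acts through $\End(Q)$. So $R$ is stable under $\fg^{\der}$. It is stable under the center of $\fg$ by Theorem \ref{known}(ii).
\end{proof}

\subsection{Proofs of the applications}
For each simple ideal $\fs$ of $\fg$, choose a nontrivial irreducible $\fs$-submodule $W_\fs$ of $\Vb$. It is a tensor factor. By Theorem \ref{known}(i), it is irreducible under $\pr_\fs(\fh)$. By Lemma \ref{factors},
\begin{equation}\label{forms}
\text{a bilinear form on $W_\fs$ invariant under $\pr_\fs(\fh)$ is invariant under $\fs$.}
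\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{thm2}, exactly one simple ideal $\fa$ of $\fh$ projects nontrivially to a given $\fs$. The module $W_\fs$ restricts to $W_\fa$ or its dual, so \eqref{forms} gives $\pr_\fs(\fa)=\fs$. By Lemma \ref{factors}, $\fa$ projects nontrivially to no other simple ideal. Thus $\fa=\fs$, and Theorem \ref{known}(ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix $\ell,\ell'$, and let $v\nmid2\ell\ell'$ be a place of good reduction that satisfies Theorem \ref{known}(iv) for both primes. By Theorem \ref{known}(v), after conjugation in $\bG(\C)$ the groups $\bG_\ell(\C)$ and $\bG_{\ell'}(\C)$ contain the same Frobenius element at $v$. They then share the maximal torus $\bT$ that it generates. We show that they have the same roots.

It suffices to compare the projections of their Lie algebras to each $\fs$. These are simple by Theorem \ref{thm2}, and of classical type. Both act on $W_\fs$ by an irreducible minuscule representation, with the same weights. The weights determine the invariant metric up to scale. The shortest nonzero differences of weights are exactly the short roots, where all roots count as short in the simply laced case.

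The short roots determine a classical irreducible root system unless they form a system $D_k$ with $k\geq3$, which may or may not extend to $C_k$. For $C_k$ the long roots are twice the weights, and $W_\fs$ is symplectic. For $D_k$ with the same weights, $W_\fs$ is orthogonal. By \eqref{forms}, these two cases cannot occur at $\ell$ and $\ell'$ respectively.

So the roots agree. The trace form on $\Lie\bT$ determines the coroots from them. Hence there is an isomorphism $\bG_\ell(\C)\cong\bG_{\ell'}(\C)$ that is the identity on $\bT$. The two representations on $V\otimes\C$ have the same character, so this isomorphism is conjugation by an element of $\GL(V\otimes\C)$.

It follows that the dimension of the space of Tate classes in each degree is independent of $\ell$. The dimension of the span of algebraic classes is independent of $\ell$ by comparison with Betti cohomology. This proves the second assertion.

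Finally, our isomorphism matches the Frobenius elements at $v$. So the characteristic polynomials on the abelian parts of $H^i$ at $\ell$ and $\ell'$ agree for a set of places $v$ of density one, and for every choice of complex embeddings. The abelian part at $\ell$ is Hodge--Tate, so it belongs to a strictly compatible system of sums of algebraic Hecke characters \cite[\S2.2]{Hu16}. By the Chebotarev theorem, every member of that system above $\ell'$ is the abelian part at $\ell'$. Its Frobenius polynomials have coefficients in $\Q_{\ell'}$ at all places above almost all $\ell'$, and hence in $\Q$.
\end{proof}

\appendix
\section{Geometry of Hecke orbits}

We keep the notation of \S\ref{sec:orbit} and prove Proposition \ref{zero}. Only two properties of $N$ are used: it is a subgroup of $\bS(F_\lambda)$, and it contains a nontrivial unipotent one-parameter subgroup.

\subsection{Stabilizers of subvarieties}

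\begin{lemma}\label{bounded}
Let $U'\subset\bS(F_\lambda)$ be compact open. Let $Z$ be an irreducible analytic component of the inverse image in $X$ of a proper irreducible subvariety of $Y_{U'}$, and suppose $x\in Z$. Then the stabilizer $\Lambda_Z$ of $Z$ in $\Lambda$ is bounded in $\bS(F_\lambda)$.
\end{lemma}

\begin{proof}
If $Z=\{x\}$, then $\Lambda_Z$ acts by Hodge automorphisms of $V\otimes F$. It centralizes $\bG$, so it is central in $\bS$.

Suppose $\dim Z>0$. Let $\mathfrak d$ be the Lie algebra of the Zariski closure of $\Lambda_Z\cap U'$ in $\bM$. It is normalized by $\Lambda_Z$, since compact open subgroups are commensurable. It is the algebraic monodromy Lie algebra of the subvariety, and it is nonzero because $X$ is a bounded domain. By \cite[Thm.~1]{An92}, it is normalized by the generic Mumford--Tate group on $Z$. That group contains $\bG$, because $x\in Z$.

The projection $\Lie\bG\to\fs_0$ is surjective, and $\operatorname{ad}\fs_0$ generates the algebra $\End_{F_0}(\fs_0)$. Therefore $\mathfrak d=\fs_0\otimes_{F_0}F'$ for a nonzero $F_0$-subspace $F'\subset F$. As $\mathfrak d$ is closed under brackets, $F'$ is closed under products. So $F'$ is a subfield.

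If $F'\neq F$, then $F'\subset F_1$ by (c). In a basis of $\fs_0$, the adjoint matrices of the elements of $\Lambda_Z$ have entries in $F_1$. These entries are bounded at $\lambda^*$, since $\Lambda\subset U^\lambda$. By (b) they are bounded at $\lambda$, as required.

If $F'=F$, then $\Lambda_Z\cap U'$ is Zariski dense in $\bM$. The Lie algebra of its closure in $\bS(F_\lambda)$ is then a nonzero ideal, so this closure is open. An unbounded open subgroup of $\bS(F_\lambda)$ is the whole group, by \cite{Pr82} and \cite[Thm.~7.6]{PR94}. So if $\Lambda_Z$ were unbounded, it would be dense, and we would have $\Lambda=(\Lambda\cap U')\Lambda_Z$. The inverse image $(\Lambda\cap U')Z$ of our subvariety would then be a proper closed $\Lambda$-stable subset of $X$. This is impossible: $\bS(F_\lambda)$ is not compact, so $\Lambda$ is dense in $\bM(\R)$ by strong approximation.
\end{proof}

\subsection{Proof of Proposition \ref{zero}}
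Degrees are computed with respect to $\cL$ on Baily--Borel compactifications. This bundle is compatible with change of level and with right translation by $\bS(F_\lambda)$. For an integer $r\geq0$, put
$$N_r:=\{g\in N:\|g\|\leq\ell^r\},\qquad U_r:=\bigcap_{g\in N_r}gUg^{-1}.$$
Then $N_rN_{r'}\subset N_{r+r'}$. The group $U_r$ contains the congruence subgroup of level $\ell^{2r+1}$, and $N$ contains a unipotent one-parameter subgroup. Hence
\begin{equation}\label{growth}
[U:U_r]\leq e^{C(r+1)},\qquad |N_rU/U|\geq C^{-1}e^{r/C}.
\end{equation}

Suppose $s$ vanishes at $[x,g]$ for all $g\in N_R$. We must show that $R\leq C\log(2\Delta)$. For $0\leq r\leq R$, let $W_r\subset Y_{U_r}$ be the common zero locus of the right translates of $s$ by the elements of $N_r$. It is cut out by sections of $\cL^\Delta$. By B\'ezout's inequality and \eqref{growth}, the degrees of its irreducible components add up to at most
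\begin{equation}\label{bezout}
\Delta^n\deg Y_{U_r}\leq\Delta^ne^{C(r+1)}.
\end{equation}
The locus $W_r$ contains $[x,g]$ for every $g\in N_{R-r}$. Let $d_r$ be the largest dimension of a component of $W_r$ through one of these points. Then $n>d_0\geq d_1\geq\dots\geq d_R\geq0$.

Suppose $d_r=d_{r+r'}$, where $r+r'\leq R$. Choose a component of $W_{r+r'}$ of this dimension through a point $[x,g]$ with $g\in N_{R-r-r'}$. It is the image of $Z\times\{g\}$, where $Z\ni x$ is as in Lemma \ref{bounded}. For $k\in gN_{r'}$, the image $Z_k$ of $Z\times\{k\}$ in $Y_{U_r}$ is an irreducible subvariety of $W_r$ of dimension $d_r$. It passes through $[x,k]$, and $k\in N_{R-r}$. So it is a component of $W_r$.

By Lemma \ref{bounded}, $\Lambda_Z$ lies in a maximal compact subgroup $U^*$ of $\bS(F_\lambda)$. The image $Z^*$ of $Z$ in $Y_{U^*}$ is birational to $\Lambda_Z\backslash Z$. There are only finitely many conjugacy classes of maximal compact subgroups, so $\deg Z^*\geq1/C$. Similarly, $Z_k$ is birational to $(\Lambda_Z\cap kU_rk^{-1})\backslash Z$, which gives
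$$\deg Z_k=|\Lambda_ZkU_r/U_r|\cdot\deg Z^*.$$
Moreover, $Z_k=Z_{k'}$ holds exactly when $k'\in\Lambda_ZkU_r$. The degrees of the distinct $Z_k$ therefore add up to
$$|\Lambda_Z\,gN_{r'}U_r/U_r|\cdot\deg Z^*\ \geq\ C^{-1}|N_{r'}U/U| .$$
Comparing with \eqref{growth} and \eqref{bezout}, we get $r'\leq C(r+\log(2\Delta))$.

Thus, starting from any $r$, the sequence of dimensions either ends or drops within $C(r+\log(2\Delta))$ further steps. It can drop fewer than $n$ times. Hence $R\leq C\log(2\Delta)$. \qed

\end{document}
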